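\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sym}{\operatorname{sym}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\p}{\partial}
\newcommand{\z}{\zeta}
\newcommand{\zb}{{\bar\zeta}}
\newcommand{\bn}{\bar\nabla}
\newcommand{\uu}{\mathfrak u}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\PP}{\mathcal P}

\title{Bessel Functions, a Singular Gauge and the Conical Ricci Flow.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
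\maketitle

\begin{abstract}
Starting from the work of Chen and Wang on the conical K\"ahler-Ricci flow, we solve the corresponding Riemannian problem. For all cone angles less than $2\pi$ along a submanifold of codimension two, the angle-preserving Ricci flow exists for a short time as a space-time, and it is unique up to diffeomorphism. If the angles are at most $\pi$, it is a Ricci flow in the classical sense, and the convergence theorems of Hamilton and Brendle-Schoen hold for it. If one angle exceeds $\pi$, a dense set of initial metrics has no classical solution. The main tool is a correction of order $1/r$ to DeTurck's vector field, for which the linearized equations reduce to Bessel heat equations.
\end{abstract}

\section{Introduction.}

Let $M$ be a closed connected manifold of dimension $n\ge3$, let $\Sigma\subset M$ be a closed submanifold of codimension two, and put $M^\circ=M\setminus\Sigma$. Attach a number $\beta\in(0,1)$ to each component of $\Sigma$. A Euclidean structure and a metric connection on the normal bundle give polar coordinates $(r,\theta)$ and a local connection form $\mathcal A$ near $\Sigma$. Together with a metric $g_\Sigma$ they define the model metric of cone angle $2\pi\beta$,
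\[
\bar g=dr^2+\beta^2r^2(d\theta+\mathcal A)^2+g_\Sigma .
\]
We extend $\bar g$ and $r>0$ smoothly to $M^\circ$.

For K\"ahler metrics singular along a divisor, Chen and Wang \cite{CW} showed that the Ricci flow can be run for a short time without changing the cone angle. Their work builds on Donaldson's linear theory \cite{Don}, and they raised the prospect of conical flows in real geometry. In this paper we construct the conical Ricci flow for general Riemannian metrics. A new phenomenon appears: when the angle exceeds $\pi$, the flow still exists and is unique, but points of $M^\circ$ can be carried into $\Sigma$.

We recall what is known. The K\"ahler theory was developed further in \cite{CW2,LZ,GS}. On surfaces, the angle-preserving flow is due to Yin \cite{Yin} and Mazzeo-Rubinstein-Sesum \cite{MRS}, and the Yamabe flow with edges is due to Bahuaud-Vertman \cite{BV}. All of these are scalar equations. For the full system, the closest work is that of Vertman \cite{Ve}; see also \cite{KV}. He constructs the Ricci-DeTurck flow on edge spaces under a spectral hypothesis called tangential stability, and passes to the Ricci flow under further conditions. Flows which smooth out an edge are studied by Lavoyer \cite{La}.

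We use the following class of metrics. Like $\beta$, the exponent $\alpha$ may depend on the component of $\Sigma$.

\begin{Def}\label{metric}
Let $0<\alpha<1$. A smooth metric $g$ on $M^\circ$ is an \emph{$(\alpha,\beta)$ metric} if
\[
C^{-1}\bar g\le g\le C\bar g,\qquad |\bn^kg|\le C_kr^{\alpha-k}\quad(k\ge1).
\]
The exponent $\alpha$ is \emph{admissible} if
\[
\alpha<\tfrac1\beta-2\ \text{ where }\beta<\tfrac12,\qquad
\alpha>\max\{\tfrac12,\,2-\tfrac1\beta\}\ \text{ where }\beta>\tfrac12 .
\]
\end{Def}

Such a metric has cone angle $2\pi\beta$ along $\Sigma$ (see Section \ref{setup}), and its curvature may be unbounded. Since $\alpha$ can be decreased, admissibility does not restrict the metric when $\beta\le\frac12$. The edge-cone metrics of Atiyah-LeBrun \cite{AL} have an admissible exponent for every $\beta$.

\begin{Def}\label{flow}
An \emph{$(\alpha,\beta)$ Ricci flow} on $[0,T]$ consists of metrics $g(t)$ and vector fields $W(t)$, smooth on $M^\circ\times[0,T]$, such that
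\begin{equation}\label{RF}
\p_tg=-2\Ric(g)+L_Wg,
\end{equation}
the $g(t)$ are $(\alpha,\beta)$ metrics with uniform constants, and $|\p_t^j\bn^kW|\le C_{j,k}r^{\alpha-1-k-2j}$ for $j,k\ge0$. It is \emph{classical} if $W=0$. Two flows $(g,W)$ and $(\tilde g,\tilde W)$ are \emph{equivalent} if there is a smooth family of diffeomorphisms $\Phi_t$ of $M^\circ$ with
\[
\Phi_0=\mathrm{id},\qquad g=\Phi^*\tilde g,\qquad \p_t\Phi=d\Phi(W)-\tilde W\circ\Phi .
\]
\end{Def}

Thus $M^\circ\times[0,T]$, with time vector field $\p_t-W$, is a Ricci flow space-time in the sense of Kleiner-Lott \cite{KL}, and an equivalence is an isomorphism of space-times. Our main theorem is the following.

\begin{thm}\label{main}
Let $0<\beta<1$, let $\alpha$ be admissible, and let $g_0$ be an $(\alpha,\beta)$ metric.
\begin{itemize}
\item There is an $(\alpha,\beta)$ Ricci flow on an interval $[0,T_0]$ with $g(0)=g_0$. The time $T_0>0$ depends on $g_0$ only through the constants in Definition \ref{metric}.
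\item Any two $(\alpha,\beta)$ Ricci flows on an interval $[0,T]$ with initial metric $g_0$ are equivalent.
\end{itemize}
\end{thm}

The flow improves the curvature at once.

\begin{thm}\label{reg}
Along an $(\alpha,\beta)$ Ricci flow on $[0,T]$ with $\alpha$ admissible,
\[
|R|\le C,\qquad |\Rm|\le C(1+r^{\frac1\beta-2})
\]
on compact subintervals of $(0,T]$. In particular $\Rm\in L^2$ for $t>0$. The infimum of the scalar curvature $R$ is nondecreasing on $[0,T]$.
\end{thm}

The next two theorems show that $\pi$ is exactly the angle up to which $W$ can always be removed.

\begin{thm}\label{small}
Suppose $\beta\le\frac12$ on every component. Let $g_0$ be an $(\alpha,\beta)$ metric with $\alpha$ admissible, and let $0<\alpha'<\alpha$. There is a unique maximal solution of $\p_tg=-2\Ric$, $g(0)=g_0$, on an interval $[0,T_{\max})$ with $T_{\max}>0$, which is a classical $(\alpha',\beta)$ Ricci flow on compact subintervals. It satisfies $|\Rm|\le Ct^{\frac\alpha2-1}$ for small $t$. If $T_{\max}<\infty$, then $\sup|\Rm|$ is unbounded as $t\to T_{\max}$.
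\end{thm}

We say that a metric \emph{flows classically} if it is the initial value of a classical $(\alpha',\beta)$ Ricci flow on some $[0,T]$, where either $\alpha'$ is admissible, or $\alpha'>0$ is arbitrary and $\Ric$ is bounded on compact subintervals of $(0,T]$.

\begin{thm}\label{large}
Suppose $\beta>\frac12$ on a component $\Sigma_0$, with normal bundle $N$.
\begin{enumerate}
\item Let $g_0=\bar g+r^{1/\beta}K(\mathbf n)$ near $\Sigma_0$, where $K$ is a smooth section of $N^*\otimes S^2T^*\Sigma_0$ and $\mathbf n$ is the unit normal direction of the point. If $\tr K\not\equiv0$, then $g_0$ does not flow classically.
\item Let $g_0$ be any $(\alpha,\beta)$ metric, and let $\mu\le2-\alpha$ be such that $|\Ric(g_0)|\le Cr^{-\mu}$ near $\Sigma_0$. There is a tensor $h$ with $|\bn^kh|\le C_kr^{2-\mu-k}$ for $k\ge0$, such that at most one of the $(\alpha,\beta)$ metrics $g_0+sh$, $|s|\le1$, flows classically.
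\end{enumerate}
\end{thm}

\begin{rmk}
The choice $\mu=2-\alpha$ shows that the metrics which do not flow classically are dense. The choice $g_0=\bar g$, $\mu=0$ gives examples of bounded curvature. If $g_0$ is flat near $\Sigma_0$, we obtain examples which are flat along $\Sigma_0$ to any prescribed finite order.
\end{rmk}

\begin{rmk}
The quantity $\tr K$ plays the role of the mean curvature of $\Sigma$. A point has no mean curvature and a divisor is minimal, which indicates why the obstruction is absent in \cite{CW,Yin,MRS}. That the Einstein equation forces a conical locus to be minimal was derived formally by Lewkowycz-Maldacena \cite{LM}. The angle $\pi$ is also the familiar threshold for bounded curvature of K\"ahler cone metrics; see Brendle \cite{Br2}.
\end{rmk}

As an application we extend the sphere theorems of Hamilton \cite{Ha1}, B\"ohm-Wilking \cite{BW}, Brendle-Schoen \cite{BS} and Brendle \cite{Br1}. The angles need not be orbifold angles.

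\begin{thm}\label{sphere}
In the setting of Theorem \ref{small}, assume one of the following.
\begin{itemize}
\item $n=3$ and $\Ric(g_0)\ge cg_0$ for some $c>0$.
\item $n\ge4$ and the curvature tensors of $g_0$ lie in a compact subset of the open cone PIC1. This holds if the sectional curvatures lie in a compact subset of $(1,4]$.
\end{itemize}
Then $T_{\max}<\infty$, and $g(t)/(2(n-1)(T_{\max}-t))$ converges, uniformly on $M^\circ$ and smoothly on compact sets, to an $(\alpha',\beta)$ metric of constant sectional curvature $1$.
\end{thm}

Theorem \ref{main} rests on a Schauder estimate for two linear operators: $\LL$, which governs the metric, and $\MM$, which governs the diffeomorphisms. They are defined in Section \ref{setup}, together with the weighted H\"older spaces.

\begin{thm}\label{schauder}
Let $g_0$ be an $(\alpha,\beta)$ metric with $\alpha$ admissible. For small $T$ the maps
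\[
\LL:X^\alpha_T\to Y^\alpha_T,\qquad \MM:X^{1+\alpha}_T\to Y^{1+\alpha}_T
\]
are isomorphisms, and their inverses are bounded independently of $T$. The bound and the range of $T$ depend on $g_0$ only through the constants in Definition \ref{metric}.
\end{thm}

As in \cite{Don,CW}, we separate variables on the flat cone and use Bessel heat kernels. What is new is the gauge. In DeTurck's gauge \cite{DeT}, one angular mode of the metric has the indicial roots $\pm(2-\frac1\beta)$, as in the deformation theory of cone-manifolds \cite{HK,MM}. For $\beta>\frac12$ neither root is suitable. The root $2-\frac1\beta$ comes with an unbounded vector field, of size $r^{1-1/\beta}$, which displaces the cone point. The root $\frac1\beta-2$ is the geometric one, but it gives an unbounded perturbation of the metric. That perturbation is a Lie derivative, so its exponent depends on the gauge. Our gauge moves it up to $\frac1\beta$, and the condition $\alpha>2-\frac1\beta$ then discards the other root.

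Organization of this article. There are three parts:
\begin{enumerate}
\item the deduction of Theorem \ref{main} from Theorem \ref{schauder} (Section \ref{nonlinear});
\item the proof of Theorem \ref{schauder} (Section \ref{linear});
\item the expansion of the curvature at $\Sigma$ (Section \ref{curv}) and its consequences, Theorems \ref{small}, \ref{large} and \ref{sphere} (Sections \ref{secsmall}--\ref{secsphere}).
\end{enumerate}
The appendix contains the maximum principle used in the third part.

\section{Setting up and the choice of gauge.}\label{setup}

Put $b=1/\beta$. Estimates near $\Sigma$ concern one component at a time, so we write $\alpha$ and $\beta$ as constants. In a global bound such as $t^{\alpha/2-1}$ we mean the least value of $\alpha$. Constants $C$ may depend on $\bar g$, $\alpha$ and the constants in the hypotheses. We write $\varepsilon(T)$ for such a constant which tends to $0$ with $T$.

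Over a coordinate patch $y=(y_a)$ of $\Sigma$ put
\[
\varphi=\beta\theta,\qquad \z=x_1+ix_2=re^{i\varphi}.
\]
We call the multivalued coordinates $(x,y)$ \emph{sector coordinates}. One turn around $\Sigma$ rotates $x$ by $2\pi\beta$; this is the \emph{holonomy}. In these coordinates $\bar g=dr^2+r^2(d\varphi+\beta\mathcal A)^2+g_\Sigma$ is smooth across $x=0$ and invariant under all rotations of $x$. So we may use coordinate derivatives $\p$ instead of $\bn$ in Definitions \ref{metric} and \ref{flow}.

A function has \emph{weight} $w\in\mathbb Z$ if one turn multiplies it by $e^{2\pi i\beta w}$. It is then a sum of \emph{modes} $u_\nu(r,y)e^{i\nu\varphi}$ with $\nu\in w+b\mathbb Z$. Components of tensors in the frame $\p_\z,\p_\zb,\p_a$ have weights. For example $h_{\z\z}$, $h_{\z a}$, $h_{\z\zb}$ and $V^\z$ have weights $-2,-1,0$ and $1$. Integrating over a circle around $\Sigma$, and taking suprema over that circle, we get
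\begin{equation}\label{hol}
|u_\nu|\le Cr\sup|\p u|\ \text{ if }\nu\ne0,\qquad |u|\le Cr\sup|\p u|\ \text{ if }\beta w\notin\mathbb Z .
\end{equation}

An $(\alpha,\beta)$ metric satisfies $g=g^0(y)+O(r^\alpha)$, where $g^0(y)$ is invariant under the holonomy. Hence $g^0$ has no mixed terms $dx\,dy$, and its normal part is a multiple of $|dx|^2$ unless $\beta=\frac12$. In all cases a linear change of $x$ and of $y$, commuting with the holonomy, turns $g^0(y)$ into $|dx|^2+|dy|^2$. This is the \emph{flat cone} of angle $2\pi\beta$. Along an $(\alpha,\beta)$ Ricci flow, (\ref{RF}) gives
\begin{equation}\label{family}
|\p_t^j\p^kg|\le Cr^{\alpha-k-2j}\qquad(j+k\ge1).
\end{equation}

\begin{Def}
Fix a small $c>0$ and let $T\le1$. For $z=(p,t)\in M^\circ\times[0,T]$ let $U_z=B(p,cr(p))\times([t-r(p)^2,t]\cap[0,T])$. Using the parabolic H\"older seminorm of exponent $\frac12$, put
\[
\|u\|_s=\sup_z\,r(p)^{-s}\Big(\sup_{U_z}|u|+r(p)^{1/2}[u]_{\frac12,\frac14;U_z}\Big).
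\]
For $\sigma\in\{\alpha,1+\alpha\}$, the space $Y^\sigma_T$ has the norm $\|f\|_{\sigma-2}$. The space $X^\sigma_T$ consists of tensors which vanish at $t=0$, with the norm
\[
\|u\|_X=\|\p_tu\|_{\sigma-2}+\sum_{k=0}^2\|\bn^ku\|_{\min\{0,\sigma-k\}} .
\]
\end{Def}

Lower order terms are small on short time intervals:
\begin{equation}\label{eps}
\|\bn^ku\|_s\le\varepsilon(T)\|u\|_X\qquad\text{if }k\le1,\ s\le0,\ s<\sigma-k .
\end{equation}
On $\{r\ge\delta\}$ this follows from $|u|\le C_\delta T\|u\|_X$ by interpolation. On $\{r<\delta\}$ we gain a positive power of $\delta$, directly if $k>\sigma$, and by integrating $\bn^{k+1}u$ radially up to $r=\delta$ if $k<\sigma$. We choose $\delta$ first and then $T$.

We now define the gauge. For a symmetric $2$-tensor $h$ near $\Sigma$, let $\lambda(h)$ be half the $\bar g$-trace of its restriction to the normal discs, and let $h^\circ$ be the trace-free part of this restriction. Let $h(\p_r,\cdot)^\top$ be the part of $h(\p_r,\cdot)$ which is $\bar g$-orthogonal to the discs. Take a cutoff $\chi(r)$ which equals $1$ near the components with $\beta>\frac12$ and is supported near those components. Put
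\begin{gather}
\uu(h)=-\frac\chi r\Big(2h^\circ(\p_r,\cdot)+\frac32h(\p_r,\cdot)^\top\Big),\qquad U(g)=\lambda(g)^{-1}g^{-1}\uu(g),\notag\\
W(g)^k=g^{ij}(\Gamma_{ij}^k-\bar\Gamma_{ij}^k)+U(g)^k.\label{gauge}
\end{gather}
In sector coordinates let $h^\#$ be the sum of the components of nonzero weight. Then $\uu(h)$ has the form $r^{-1}F\,h^\#+F'h$, where $F,F'$ are smooth functions of $(x,y,x/r)$. For $\frac12<\beta<1$ neither $\beta$ nor $2\beta$ is an integer, so (\ref{hol}) applies to $h^\#$. Hence $W(g)=O(r^{\alpha-1})$ for every $(\alpha,\beta)$ metric. The operators of Theorem \ref{schauder} act on symmetric $2$-tensors and on vector fields:
\begin{align*}
\LL h&=\p_th-g_0^{ij}\bn_i\bn_jh-2\lambda(g_0)^{-1}\sym\bn\uu(h),\\
\MM V&=\p_tV-g_0^{ij}\bn_i\bn_jV-\lambda(g_0)^{-1}g_0^{-1}\uu\big(2\sym(g_0\bn V)\big).
\end{align*}

\section{Proof of Theorem \ref{main} assuming Theorem \ref{schauder}.}\label{nonlinear}

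The existence statement is contained in the next proposition.

\begin{prop}\label{exist}
For small $T_0$, equation (\ref{RF}) with $W=W(g)$ has a solution with $g(0)=g_0$ which is an $(\alpha,\beta)$ Ricci flow on $[0,T_0]$. Two such solutions agree for a time which depends only on their constants. On compact subintervals of $(0,T_0]$,
\begin{equation}\label{tang}
|\p_{y,t}^lg|\le C_l,\qquad|\p_x^k\p_{y,t}^lg|\le C_{k,l}\,r^{\alpha-k}\qquad(k\ge1,\ l\ge0).
\end{equation}
\end{prop}

\begin{proof}[Proof of Proposition \ref{exist}]
By DeTurck's computation the equation reads
\begin{equation}\label{DT}
\p_tg=g^{ij}\bn_i\bn_jg+2\lambda(g)^{-1}\sym\bn\uu(g)+Q ,
\end{equation}
where $Q$ is a polynomial of degree two in $(\bn g,\uu(g))$ with coefficients smooth in $(x,y,g)$. Write it as $\LL h=\mathcal N(h)$ with $h=g-g_0$. Then $\mathcal N(0)$ is bounded in $Y^\alpha_T$. Let $\|h_1\|_X,\|h_2\|_X\le K$ and $u=h_1-h_2$. Each term of $\mathcal N(h_1)-\mathcal N(h_2)$ is of one of three kinds:
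\begin{itemize}
\item $\bn^2u$ or $\bn\uu(u)$, times a coefficient with $\|\cdot\|_0\le C\|h_1\|_0$;
\item $\bn u$ or $\uu(u)$, times a coefficient with $\|\cdot\|_{\alpha-1}\le C_K$;
\item $u$, times a coefficient with $\|\cdot\|_{\alpha-2}\le C_K$.
\end{itemize}
By (\ref{hol}) and (\ref{eps}), each has norm at most $C_K\varepsilon(T)\|u\|_X$ in $Y^\alpha_T$. So for every large $K$, the map $\LL^{-1}\mathcal N$ is a contraction of the ball of radius $K$ once $T$ is small. This gives a solution and its uniqueness. The classical Schauder estimates, applied repeatedly to $g-g(z)$ on the rescaled cylinders $U_z$, give (\ref{family}), and hence the bounds on $W(g)$.

For (\ref{tang}) we use Angenent's parameter trick \cite{An}. Let $\eta(r,y)$ be a cutoff in a sector chart, independent of $r$ for small $r$. For small $s=(s_0,s_a)$ let $\psi_t$ be the flow of $\xi=\eta\sum s_a\p_a$, and put
\[
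g_s(t)=\psi_t^*\,g((1+s_0)t).
\]
This solves (\ref{DT}) with three changes: the background data are pulled back by $\psi_t$, the right side is multiplied by $1+s_0$, and $L_\xi g_s$ is added. The maps $\psi_t$ are smooth in sector coordinates, preserve $r$ and commute with rotations. Therefore the new equation has the form $\LL h=\mathcal N_s(h)$, where $\mathcal N_s(h)\in Y^\alpha_T$ is smooth in $(s,h)$, and $\mathcal N_s-\mathcal N$ has norm and Lipschitz constant $O(|s|)$ on the ball.

By (\ref{family}), $g_s-g_0$ is bounded in $X^\alpha_T$ independently of $s$ and $T$. After shrinking $T$, it is therefore the fixed point of a contraction which depends smoothly on $s$. So $s\mapsto g_s-g_0\in X^\alpha_T$ is smooth. Differentiating at $s=0$, where $\eta=1$, bounds $\p^l_{y,t}g$ and $r^{1-\alpha}\p_x\p^l_{y,t}g$ for $t>0$.

Finally consider $\rho^{1-\alpha}(\p_xg)(\rho x,y,t)$ on $\frac12<|x|<2$. Its derivatives of all orders in $x$ alone, and in $(y,t)$ alone, are bounded independently of $\rho$. Hence so are the mixed derivatives.
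\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It remains to prove uniqueness. Let $(g,W)$ be an $(\alpha,\beta)$ Ricci flow starting at $g_0$. We put it into the gauge (\ref{gauge}), adapting Hamilton's use of the harmonic map flow \cite{Ha3}. Diffeomorphisms $\Phi_t$ with $\Phi_0=\mathrm{id}$ carry $(g,W)$ to a solution of (\ref{DT}) if
\begin{equation}\label{hm}
\p_t\Phi=\tau(\Phi)+d\Phi(W)-U(\Phi_*g)\circ\Phi ,
\end{equation}
where $\tau$ is the tension field of $\Phi:(M^\circ,g(t))\to(M^\circ,\bar g)$. We look for $\Phi=\exp_{\bar g}V$ with $V\in X^{1+\alpha}_T$ and $\|V\|_X\le K$.

In sector coordinates $\Phi=\mathcal E(p,V)$, where $\mathcal E=p+V+O(|V|^2)$ is smooth and commutes with rotations. Its $x$-component vanishes when $x=0$ and $V^x=0$. Therefore
\[
\Phi^x=(I+O(|V|))x+(I+O(|V|))V^x,
\]
with smooth coefficients. By (\ref{hol}) and (\ref{eps}), the quantities $V$, $\p V$ and $V^x/r$ have $\|\cdot\|_0\le\varepsilon(T)\|V\|_X$. So for small $T$ the geodesics defining $\Phi$ stay at a distance comparable to $r$ from $\Sigma$. The map $\Phi_t$ is a proper local diffeomorphism of $M^\circ$ homotopic to the identity, hence a diffeomorphism. Moreover $\Phi^x/r$ is a smooth nonvanishing function of
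\[
J=(p,\ x/r,\ g,\ V,\ \p V,\ V^x/r).
\]

Multiplying (\ref{hm}) by $(\p_V\mathcal E)^{-1}$ we obtain
\begin{equation}\label{hmV}
\p_tV-g^{ij}\p_i\p_jV=F_0(J)+F_1(J)\big(\p g,\,W,\,r^{-1}g^\#\big)+r^{-1}F_2(J)(\p V)^\# .
\end{equation}
Here the $F_i$ are smooth, $F_1$ and $F_2$ act linearly, and the terms with $\#$ occur only where $\beta>\frac12$. To see that the last term of (\ref{hm}) has this form, note that it involves $g$ only through the matrix $g(d\Phi^{-1}\cdot,d\Phi^{-1}\cdot)$. This matrix is rotation invariant whenever $x$, $V^x$, $g^\#$ and $(\p V)^\#$ vanish. Its $\#$-part is thus a combination of these four quantities with smooth coefficients.

By (\ref{hol}), $\|g^\#\|_\alpha\le C$ and $\|(\p V)^\#\|_\alpha\le C\|V\|_X$. By (\ref{family}) and (\ref{eps}), $\|g-g_0\|_0\le\varepsilon(T)$. The coefficients of $\p^2V$ and $r^{-1}(\p V)^\#$ in $\MM$ are those of (\ref{hmV}) at $g=g_0$, $V=0$, and the other terms of $\MM V$ are $O(r^{\alpha-1})(|V|+|\p V|)$. So (\ref{hm}) reads $\MM V=\mathcal N'(V)$, where $\mathcal N'(0)$ is bounded in $Y^{1+\alpha}_T$ and $\mathcal N'$ has Lipschitz constant $C_K\varepsilon(T)$. Theorem \ref{schauder} yields a solution for small $T$.

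Interior Schauder estimates give $|\p^kV|\le C_kr^{1+\alpha-k}$ for $k\ge2$. Hence $\Phi_*g$ is an $(\alpha,\beta)$ Ricci flow in the gauge (\ref{gauge}), and for a short time it is the solution of Proposition \ref{exist}. Thus two flows starting at $g_0$ are equivalent for a time which depends only on their constants.

To continue, pull back the second flow by the isometry obtained at the final time and repeat. By the transformation rule for Christoffel symbols, an isometry $\Phi$ between two $(\alpha,\beta)$ metrics satisfies $r\circ\Phi\asymp r$, $|\p\Phi|\le C$ and $|\p^k\Phi|\le C_kr^{1+\alpha-k}$ for $k\ge2$. The constants depend only on those of the two metrics. So the time steps do not shrink, and finitely many of them cover $[0,T]$.
\end{proof}

\section{Bessel heat kernels and proof of the Schauder estimates in Theorem \ref{schauder}.}\label{linear}

\begin{prop}\label{model}
Let $\alpha$ be admissible and $T\le1$. Let $\LL_0$ be either $\LL$ or $\MM$ on the flat cone, with $\chi\equiv1$ if $\beta>\frac12$ and $\chi\equiv0$ otherwise. There is a linear operator $G$ with the following properties. If $f\in Y$ is supported in $\{r,|y|\le1\}$, then $\LL_0Gf=f$, and $\|Gf\|_X\le C\|f\|_Y$ on $\{r\le1\}$. If $u\in X$ is supported in $\{r,|y|\le1\}$, then $G\LL_0u=u$.
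\end{prop}

\begin{proof}[Proof of Theorem \ref{schauder} assuming Proposition \ref{model}]
We discuss $\LL$; the argument for $\MM$ is the same. Cover $\Sigma$ by sector charts of radius $\rho$ with bounded overlap. Take a partition of unity $\sum\chi_i^2=1$, where $\chi_0$ is supported away from $\Sigma$ and the other $\chi_i$ are supported in the charts and depend only on $y$ near $\Sigma$. Let $G_0$ be a classical inverse of $\LL$ on a neighborhood of the support of $\chi_0$. For $i\ge1$, freeze $g_0$ at the center of the chart. After a linear change of coordinates we get the operator of Proposition \ref{model}. Let $G_i$ be its inverse.

On the chart, $\LL$ differs from the frozen operator in two ways. The coefficients of the second derivatives and of the term containing $\uu$ change by $O(\rho^\alpha)$. The remaining terms, and the commutators with $\chi_i$, have norm $C_\rho\,\varepsilon(T)$ from $X$ to $Y$ by (\ref{hol}) and (\ref{eps}). Multiplication by $\chi_i$ has norm at most $C+C_\rho\,\varepsilon(T)$ on $X$ and on $Y$. Hence $\sum\chi_iG_i\chi_i$ is a left and a right inverse of $\LL$, up to errors of norm $C\rho^\alpha+C_\rho\,\varepsilon(T)$. Choose $\rho$ and then $T$ so that these are less than $\frac12$.
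\end{proof}

We reduce Proposition \ref{model} to the scalar operators
\[
\PP_c=\p_t-\Delta-\frac cr\p_r\qquad(c>-2)
\]
on the flat cone. They satisfy $\PP_c(r^\sigma e^{i\nu\varphi})=(\nu^2-\sigma^2-c\sigma)r^{\sigma-2}e^{i\nu\varphi}$. All equations in the rest of this section have zero initial data.

\begin{lem}\label{high}
Let $\sigma<2$. Let $f$ have a fixed weight, contain only modes with $\nu^2>\sigma^2+c\sigma$, and satisfy $\|f\|_{\sigma-2}\le1$. Then $\PP_cu=f$ has exactly one solution with such modes and with $u=O(r^\sigma)$. It satisfies
\[
\|\p_tu\|_{\sigma-2}+\sum_{k\le2}\|\p^ku\|_{\sigma-k}\le C.
\]
If $-\frac12<\sigma<0$, the same holds, for all data of weight $0$, for the system
\begin{equation}\label{AB}
\PP_{1/2}A-2r^{-2}\p_\varphi B=f_1,\qquad \PP_2B+\tfrac12r^{-2}\p_\varphi A=f_2 .
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma \ref{high}]
Solve for each mode on an exhaustion of $\{r>0\}$ by bounded domains, with zero boundary values. We have $(\PP_c+\nu^2r^{-2})|u_\nu|\le r^{\sigma-2}$, so the maximum principle gives $|u_\nu|\le C(1+\nu^2)^{-1}r^\sigma$. Pass to the limit and sum over $\nu$. This gives a solution with $|u|\le Cr^\sigma$, and the Schauder estimates on the cylinders $U_z$ give the rest. For uniqueness, compare each mode with
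\[
\epsilon\big(r^{\sigma'}+e^{Ct}(1+r^2+|y|^2)^2\big),
\]
where $\sigma'$ is slightly less than $\sigma$, and let $\epsilon\to0$.

For (\ref{AB}), the pair $(|A_\nu|,|B_\nu|)$ is a subsolution of a cooperative system, with coupling coefficients $2|\nu|r^{-2}$ and $\frac12|\nu|r^{-2}$. Applied to $(2r^\sigma,r^\sigma)$, this system gives $r^{\sigma-2}$ times
\[
\Big(2(\nu^2-|\nu|)-2\sigma(\sigma+\tfrac12),\ \ \nu^2-|\nu|-\sigma(\sigma+2)\Big).
\]
Since $\nu=0$ or $|\nu|\ge b>1$, both entries are at least $C^{-1}(1+\nu^2)$. The previous argument now applies, with each barrier multiplied by the vector $(2,1)$.
\end{proof}

\begin{lem}\label{low}
Let $\sigma\in\{\alpha,1+\alpha\}$ and $\sigma+c>0$. If $f=f(r,y,t)$ and $\|f\|_{\sigma-2}\le1$, then $\PP_cv=f$ has a solution $v(r,y,t)$, linear in $f$, such that
\[
\|\p_tv\|_{\sigma-2}+\sum_{\sigma<k\le2}\|\p^kv\|_{\sigma-k}\le C,\qquad \sum_{k<\sigma}\|\p^kv\|_0\le C\ \text{ on }\{r\le1\}.
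\]
If $f=\PP_cv'$, where $v'(r,y,t)$ is bounded, has bounded support and satisfies $\p_rv'=O(r^{\sigma-1})$, then $v=v'$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{low}]
With respect to the measure $r'^{1+c}dr'dy'$, the operator has the heat kernel
\[
H_\tau=\frac{(rr')^{-c/2}}{2\tau}\,e^{-\frac{r^2+r'^2}{4\tau}}\,I_{c/2}\Big(\frac{rr'}{2\tau}\Big)\,(4\pi\tau)^{-\frac{n-2}2}e^{-\frac{|y-y'|^2}{4\tau}} .
\]
The function $z^{-c/2}I_{c/2}(z)$ is even and entire, and $I_{c/2}$ and its derivatives are $O(z^{-1/2}e^z)$ for $z\ge1$; see \cite{Wa}. Since $\sigma+c>0$, the function $r'^{\sigma-2}$ is locally integrable for our measure. By scaling we get, at each fixed time,
\[
|H_\tau f|\le C(r^2+\tau)^{\frac\sigma2-1},\qquad
|\p_\tau^j\p_{r,y}^kH_\tau f|\le C\tau^{\frac{\sigma-k}2-1-j}\ \text{ for }r\le2\sqrt\tau .
\]
Define $v(t)=\int_0^tH_{t-t'}f(t')\,dt'$. Fix $z=(x_0,y_0,t_0)$ and put $\rho=|x_0|$. Split $v=v_1+v_2$ according as $t'>t_0-2\rho^2$ or not. The first bound gives $|v_1|\le C\rho^\sigma$ on $U_z$.

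On $\{r\le2\rho,\ t_0-\rho^2\le t\le t_0\}$, the second bound shows that $|\p_t^j\p^k_{r,y}v_2|$ is at most $C$ if $k+2j<\sigma$, and at most $C\rho^{\sigma-k-2j}$ if $k+2j>\sigma$. Let $\ell$ be the Taylor polynomial of $v_2$ of degree less than $\sigma$ at $(0,y_0,t_0)$. It has bounded coefficients. It depends only on $y$, because $v_2$ is even in $r$. Thus $\PP_c\ell=0$ and $|v-\ell|\le C\rho^\sigma$ on $U_z$. The Schauder estimate for $v-\ell$ proves the bounds.

For the last statement apply Green's formula to $v'$ and $H$. The boundary term $r^{1+c}(H\p_rv'-v'\p_rH)$ is $O(r^{\sigma+c})$ as $r\to0$, so it tends to zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{model}]
Case 1: $\beta\le\frac12$. Both operators act on each component as $\PP_0$. For $\LL$ we take $\sigma=\alpha$. By admissibility every nonzero mode of weight $|w|\le2$ has $|\nu|>\alpha$. Lemma \ref{high} handles these modes and Lemma \ref{low} handles $\nu=0$.

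For $\MM$ we take $\sigma=1+\alpha$. Every mode of weight $|w|\le1$ has $|\nu|>1+\alpha$, or $\nu=0$, or $|\nu|=1$. In the last case $\PP_0(re^{\pm i\varphi}v)=re^{\pm i\varphi}\PP_2v$, and Lemma \ref{low} applies to $v$ with $\sigma=\alpha$.

Case 2: $\beta>\frac12$, the operator $\LL$. Write
\[
h_{\z\z}=\zb\,q,\qquad h_{\z a}=\zb\,(A_a+iB_a),
\]
where $q$ has weight $-1$ and $A_a,B_a$ are real of weight $0$. Then $\uu(h)_\z=-2q$ and $\uu(h)_a=-3A_a$. We use the identities
\[
\Delta(\zb u)=\zb\Delta u+4\p_\z u,\qquad \zb^{-1}\p_\z=\tfrac12r^{-2}(r\p_r-i\p_\varphi).
\]
They give
\begin{align*}
\zb^{-1}(\LL h)_{\z\z}&=\PP_0q,\\
\zb^{-1}(\LL h)_{\z a}&=\big(\PP_{1/2}A_a-2r^{-2}\p_\varphi B_a\big)+i\big(\PP_2B_a+\tfrac12r^{-2}\p_\varphi A_a\big)+2\zb^{-1}\p_aq,\\
(\LL h)_{\z\zb}&=\PP_0h_{\z\zb}+4\Re\p_\zb q,\\
(\LL h)_{aa'}&=\PP_0h_{aa'}+3(\p_aA_{a'}+\p_{a'}A_a).
\end{align*}
We solve these equations in order. The modes of $q$ satisfy $|\nu|\ge b-1>1-\alpha$, so Lemma \ref{high} applies with $\sigma=\alpha-1$. The second equation is (\ref{AB}) with $\sigma=\alpha-1>-\frac12$. The last two have weight $0$, and they are solved by Lemmas \ref{high} and \ref{low} with $\sigma=\alpha$.

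Case 3: $\beta>\frac12$, the operator $\MM$. Lower the index and write $V_\z=\zb v$, where $v$ has weight $0$. Then
\[
\zb^{-1}(\MM V)_\z=\PP_0v,\qquad(\MM V)_a=\PP_{-3/2}V_a+3\p_a\Re v .
\]
Solve the first equation with $\sigma=\alpha$ and the second with $\sigma=1+\alpha$. In the second, the nonzero modes satisfy $\nu^2>1>\sigma^2-\frac32\sigma$, and for the zero mode $\sigma+c=\alpha-\frac12>0$. So both lemmas apply.

This defines $G$. If $u\in X$ has bounded support, then (\ref{hol}), applied to $u$ and to $\p u$, shows that each of its pieces lies in the uniqueness class of the lemma used for that piece. Hence $G\LL_0u=u$.
\end{proof}

\section{Behavior of the curvature near the singular set.}\label{curv}

In this section $(g,W)$ is the solution of Proposition \ref{exist}, and $t$ lies in a compact subinterval of $(0,T_0]$. Let $O_s$ be the class of functions in a sector chart with
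\[
|\p_x^k\p_{y,t}^lu|\le C_{k,l}\,r^{s-k}\qquad(k,l\ge0).
\]
By (\ref{tang}), $g$ and the tensor $\dot g=\p_tg$ are smooth functions of $(y,t)$ modulo $O_\alpha$. We make a linear change of $x$, smooth in $(y,t)$ and commuting with the holonomy, so that
\[
g=|dx|^2+\gamma_{aa'}(y,t)\,dy_a\,dy_{a'}+O_\alpha .
\]
This preserves the classes $O_s$. We have $\Gamma,W\in O_{\alpha-1}$ and $\Rm\in O_{\alpha-2}$. Put
\[
s_0=\min\{0,b-2\},\qquad \delta=\alpha+s_0>0 .
\]

\begin{prop}\label{expansion}
\begin{enumerate}
\item $W$ is continuous up to $\Sigma$ and tangent to it.
\item Modulo $O_\delta$, every component of $\nabla W$, $\Ric$ and $\Rm$ is a smooth function of $(y,t)$, with one exception. The components $\nabla_\z W_\z$, $\Ric_{\z\z}$ and $R_{\z a\z a'}$ may contain a further term $c(y,t)\z^{b-2}$, and likewise for their conjugates.
\item If $\beta\le\frac12$, then $|\nabla R|$ is bounded.
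\item If $\beta>\frac12$ and $H\z^{b-2}$ is the singular term of $\Ric_{\z\z}$, then $W^\z-\frac2{b-1}\bar H\,\zb^{\,b-1}\in O_s$ for every $s<1$.
\end{enumerate}
\end{prop}

We call the elements of $w+b\mathbb Z$ the \emph{exponents} of weight $w$.

\begin{lem}\label{dbar}
Let $u\in O_s$ have weight $w$, and let $\p_\zb u\in O_{s'-1}$, where $s'>s$ is not an exponent. Then $u-\sum c_\nu(y,t)\z^\nu\in O_{s'}$. The sum runs over the exponents in $[s,s')$, and the $c_\nu$ are smooth.
\end{lem}

\begin{proof}[Proof of Lemma \ref{dbar}]
Let $\nu_0$ be the least exponent above $s'$, and put $e=\beta(s'-\nu_0)\in(-1,0)$. Then $v=\z^{-\nu_0}u$ is a single-valued function of $z=\z^b$, and $\p_{\bar z}v=O(|z|^{e-1})$. The Cauchy transform of $\p_{\bar z}v$ over a disc is $O(|z|^e)$, and so are its $(y,t)$-derivatives. Interior estimates bound its $z$-derivatives. It differs from $v$ by a holomorphic function with at most a pole at $0$, whose principal part gives the sum.
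\end{proof}

\begin{proof}[Proof of Proposition \ref{expansion}]
By admissibility, the only exponents of weights $0,-1,-2$ in $[\alpha-2,\delta]$ are
\begin{equation}\label{list}
0\ \ (w=0),\qquad -1\ \ (w=-1),\qquad b-2\ \ (w=-2,\text{ when }\beta\ge\tfrac12).
\end{equation}

Step 1: $W$ grows at most logarithmically. Apply $\dv-\frac12d\tr$ to $\dot g=-2\Ric+L_Wg$. By the Bianchi identity,
\begin{equation}\label{ellW}
\Delta W+\Ric(W)=\dv\dot g-\tfrac12d\tr\dot g\in O_{\alpha-1}.
\end{equation}
So if $W\in O_s$ with $s<0$, then $\p_\zb\p_\z W\in O_{s+\alpha-2}$. The components of $\p_\z W$ have weights $0,-1,-2$, and those of $\p_\zb W$ are their conjugates. Repeated use of Lemma \ref{dbar} and radial integration give $W\in O_s$ for all $s<0$. One more step gives, for a small $\eta>0$,
\[
\p_\z W=c/\z+O_{\eta-1},\qquad c=c^a(y,t)\p_a .
\]
Since $W^a$ is real and single-valued, $c$ is real. Thus $W=2c\log r+O_0$.

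Step 2: the logarithm is absent. Let $X=X^a(y)\p_a$ have compact support in $y$. By Step 1, $|\Ric|\le C/r$ and $\Ric(\p_r,X)=\gamma(c,X)/r+O(r^{\eta-1})$. Hence the flux of $\Ric(X)$ through $\{r=\rho\}$ tends to $2\pi\beta\int\gamma(c,X)\,dV_\gamma$ as $\rho\to0$.

On the other hand, commuting derivatives gives the identity behind Komar's integral,
\[
2\Ric(X)_j=\nabla^i(L_Xg)_{ij}-\nabla_j\tr L_Xg-\nabla^i(dX^\flat)_{ij}.
\]
The last term has zero flux by Stokes' theorem. By (\ref{tang}), $\nabla L_Xg=O(r^{\alpha-1})$, so the other terms have flux $O(\rho^\alpha)$. Therefore $c=0$. This proves item 1, since the limit of $W$ is invariant under the holonomy. Moreover $S=\nabla W$ and $\Ric=\sym S-\frac12\dot g$ lie in $O_{\eta-1}$.

Step 3: the Bianchi identities. Suppose $\Rm\in O_s$ and $d^\nabla\Ric\in O_{s'-1}$, where $s<s'\le s+\alpha$. Modulo $O_{s'-1}$ we may drop tangential derivatives and Christoffel symbols from the second Bianchi identity and its contraction. For all $k,l$ we find
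\[
\p_xR_{aa'kl}\equiv0,\quad\p_xR_{12kl}\equiv0,\quad
\p_1R_{1akl}+\p_2R_{2akl}\equiv0,\quad\p_1R_{2akl}-\p_2R_{1akl}\equiv0 .
\]
The last two say that $\p_\zb R_{\z akl}\equiv0$ and $\p_\z R_{\zb akl}\equiv0$. By the symmetry of $\Rm$, we conclude that $\p_\zb R_{\z a\z a'}\equiv0$, and that $\p_x$ of every component other than $R_{\z a\z a'}$ and its conjugate is $\equiv0$. Starting from $s=\alpha-2$, Lemma \ref{dbar} and (\ref{list}) give $\Rm\in O_{\eta-1}$ in finitely many steps.

Step 4: the expansion. Suppose $S,\Rm\in O_s$ with $-1<s\le s_0$. Take $s'\in(s,s+\alpha]$ not in the list (\ref{list}). By (\ref{ellW}) and the Ricci identity, both $\nabla^iS_{ij}$ and $\nabla_iS_{jk}-\nabla_jS_{ik}$ lie in $O_{s'-1}$. Hence so do $\p_\zb S_{\z j}$ and $\p_xS_{aj}$. By Lemma \ref{dbar},
\[
S=S^0(y,t)+2\Re\big(H(y,t)\z^{b-2}d\z^2\big)+O_{s'},
\]
where a displayed term is present only if its degree is less than $s'$. So $\Ric$ has an expansion of the same form, with the same $H$.

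In the $x$ variables the term containing $H$ is a Hessian. Therefore $d^\nabla$ of the displayed terms lies in $O_{\delta-1}$, and $d^\nabla\Ric\in O_{s'-1}$. Step 3 now gives the expansion of $\Rm$ modulo $O_{s'}$. In particular $S,\Rm\in O_{\min\{s',s_0\}}$. After finitely many steps $s=s_0$, and a last step with $s'=\delta$ proves item 2.

Step 5: items 3 and 4. If $\beta\le\frac12$, then $\p_xR\in O_{\alpha-1}$ and
\[
\Delta R=\p_tR-W\cdot\nabla R-2|\Ric|^2\in O_{\alpha-1}.
\]
So $\p_xR\in O_s$ with $s\le0$ implies $\p_\zb\p_\z R\in O_{s+\alpha-1}$. There is no exponent of weight $-1$ in $(-1,\alpha]$, and iteration proves item 3.

If $\beta>\frac12$, then $\alpha>\frac12$. In $\Gamma^\z_{\zb a}$ the two terms $\p_\zb g_{a\zb}$ cancel, so $\Gamma^\z_{\zb a}\in O_0+O_{2\alpha-1}=O_0$. By item 2 and (\ref{hol}), the normal part of $W$ lies in $O_{b-1}+O_\alpha$, so its product with $\Gamma$ lies in $O_0$. Hence $\p_\zb W^\z=2\bar H\zb^{\,b-2}+O_0$. There is no exponent of weight $1$ in $[0,1)$, and Lemma \ref{dbar} gives item 4.
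\end{proof}

\begin{proof}[Proof of Theorem \ref{reg}]
Restart the flow shortly before a given positive time. By Theorem \ref{main} it is equivalent to the solution of Proposition \ref{exist}, and the equivalence changes $r$ by a bounded factor. Proposition \ref{expansion} then bounds $\Rm$. It also bounds $R$, because $g^{\z\z}\z^{b-2}\in O_\delta$. Finally, $(\p_t-\Delta-W\cdot\nabla)R\ge0$. Lemma \ref{max}, applied to $(c-R)_+$, shows that every lower bound $R\ge c$ is preserved.
\end{proof}

\section{Cone angles at most $\pi$ and proof of Theorem \ref{small}.}\label{secsmall}

In this section $\beta\le\frac12$ and $\alpha$ is admissible. Let $Q_\rho=\{r,|y|<\rho,\ -\rho^2<t\le0\}$.

\begin{lem}\label{local}
There is $\epsilon_0>0$ with the following property. Let the symmetric tensor $u$ have finite $X^\alpha$-norm on $Q_\rho$, with no initial condition, and let
\[
\p_tu=a^{ij}\p_i\p_ju+a_1\p u+a_0u .
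\]
Suppose that, after rescaling $Q_\rho$ to $Q_1$, we have $\|a^{ij}-\delta^{ij}\|_0\le\epsilon_0$ and $\|a_1\|_{\alpha-1}+\|a_0\|_{\alpha-2}\le1$. Then $|\p u|\le C\rho^{-\alpha}r^{\alpha-1}\sup_{Q_\rho}|u|$ on $Q_{\rho/2}$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{local}]
Let $\rho=1$ and let $\eta$ be a cutoff equal to $1$ on $Q_{1/2}$. Interior estimates bound $\|u\|_0+\|\p u\|_{-1}$ on its support by $C\sup|u|$. Proposition \ref{model} gives $\|\eta u\|_X\le C\epsilon_0\|\eta u\|_X+C\sup|u|$, and we absorb the first term.
\end{proof}

Put $\Theta=\nabla-\bn$. A metric uniformly equivalent to $\bar g$ is an $(\alpha,\beta)$ metric exactly when $|\nabla^k\Theta|\le C_kr^{\alpha-1-k}$ for all $k\ge0$. If $\p_tg=-2S$, then schematically
\begin{equation}\label{Theta}
\p_t\nabla^k\Theta=\nabla^{k+1}S+\sum_{j=1}^k\nabla^jS*\nabla^{k-j}\Theta .
\end{equation}

\begin{lem}\label{uniform}
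Let $g(t)$, $0\le t<T\le\infty$, solve $\p_tg=-2S$, where $S=\Ric-\kappa g$ and $\kappa$ is constant. Assume that on compact subintervals it is a rescaling of a classical $(\alpha,\beta)$ Ricci flow. Suppose that $|\Rm|$ is bounded, and that for some $\tau\in(0,T)$ the function $m(t)=\sup_{M^\circ\times[t-\tau,t]}|S|$ is integrable on $[\tau,T)$. Then the $g(t)$ are $(\alpha,\beta)$ metrics with uniform constants.
\end{lem}

\begin{proof}[Proof of Lemma \ref{uniform}]
The metrics are uniformly equivalent, and $\p_tS=\Delta_LS+2\kappa S$, where $\Delta_L$ is the Lichnerowicz Laplacian. For $t\ge\tau$, Shi's local estimates \cite{Sh} give $|\nabla^k\Rm|\le C_kr^{-k}$, and then $|\nabla^kS|\le C_k\,m\,r^{-k}$. Put
\[
\Lambda(t)=1+\sup_{M^\circ\times[0,t]}\sum_{k\le3}r^{k+1-\alpha}|\nabla^k\Theta| .
\]
Take $\rho=c\Lambda(t)^{-1/\alpha}$, with $c$ small and independent of $t$. On a cylinder $Q_\rho$ ending at time $t$ we have $r^k|\p^kg|\le Cc^\alpha(r/\rho)^\alpha$ for $1\le k\le4$, and the equation bounds the time derivatives accordingly. After a linear change of coordinates Lemma \ref{local} applies to $S$; its $X^\alpha$-norm is finite by Theorem \ref{main} and Proposition \ref{expansion}. We get $|\nabla S|\le C\Lambda m\,r^{\alpha-1}$ where $r\le\rho/C$. For larger $r$ this follows from $|\nabla S|\le Cm/r$.

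Interior estimates for the linear equation satisfied by $\nabla S$ now give $|\nabla^kS|\le C_k\Lambda m\,r^{\alpha-k}$ for $k\ge1$. We use this for the first term of (\ref{Theta}), and $|\nabla^jS|\le Cmr^{-j}$ for the others. Thus $\Lambda(t)\le C+C\int_\tau^tm\Lambda$, and $\Lambda$ is bounded by Gronwall's lemma. Induction in (\ref{Theta}) bounds the higher derivatives.
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
Let $(g,W)$ be the solution of Proposition \ref{exist}. For $t>0$, the tensors $\Rm$, $\nabla W$ and $\p_tg$ are bounded. Also
\[
(\p_t-\Delta-W\cdot\nabla)|\Rm|\le C|\Rm|^2\le Cr^{\alpha-2}|\Rm|.
\]
Lemma \ref{max} gives the first estimate below. Lemma \ref{local} with $\rho=c\sqrt t$, followed by interior estimates, gives the second where $r\le\rho/C$. Elsewhere it follows from (\ref{family}).
\begin{equation}\label{quant}
|\Rm|\le C(r^2+t)^{\frac\alpha2-1},\qquad|\nabla^k\Ric|\le\frac{C_k\,r^{\alpha-k}}{r^2+t}\quad(k\ge1).
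\end{equation}

We claim that integral curves $p(t)$ of $-W$ do not reach $\Sigma$. Let $d(t)$ be the $g(t)$-distance from $p(t)$ to $\Sigma$. It is locally Lipschitz for $t>0$. Let $\omega(s)=(x(s),y(s))$ be a shortest unit speed path from $\Sigma$ to $p(t)$. At almost every $t$, the first variation formula gives
\[
d'=\frac12\int_0^d\p_tg(\omega',\omega')\,ds-\langle W,\omega'\rangle(d)
=-\int_0^d\Ric(\omega',\omega')\,ds-\lim_{s\to0}\langle W,\omega'\rangle .
\]
The limit exists because $\nabla W$ is bounded. To compute it, normalize $g$ to be Euclidean at $\omega(0)$. Since $\omega$ minimizes the distance to $\Sigma$,
\[
(1-o(1))\big(|x(s)|^2+|y(s)-y(0)|^2\big)^{1/2}\le s\le(1+o(1))|x(s)| .
\]
So $y(s)-y(0)=o(s)$. As $W$ is continuous and tangent to $\Sigma$, the mean of $\langle W,\omega'\rangle$ over $(0,s)$ tends to $0$. Hence the limit vanishes, and $|d'|\le Ct^{\frac\alpha2-1}d$.

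Thus $r$ changes by a bounded factor along every integral curve, and $-W$ generates diffeomorphisms $\Phi_t$ of $M^\circ$ for $0\le t\le T_0$. The metrics $\Phi_t^*g(t)$ solve $\p_tg=-2\Ric$ and satisfy (\ref{quant}). Integrating (\ref{Theta}) costs a factor $|\log r|$, so they form a classical $(\alpha',\beta)$ Ricci flow. It is unique by Theorem \ref{main}, because an equivalence between classical flows has $\p_t\Phi=0$.

A classical $(\alpha',\beta)$ flow on $[0,T]$ can be prolonged by restarting this construction, with exponent $\alpha'$, shortly before $T$. No further exponent is lost, since after time $T$ Proposition \ref{expansion} gives $|\Ric|\le C$ and $|\nabla^k\Ric|\le C_kr^{\alpha'-k}$. The time gained depends only on the constants of the flow. If $T_{\max}<\infty$ and the curvature stayed bounded near $T_{\max}$, Lemma \ref{uniform} with $\kappa=0$ would keep these constants bounded. The flow would then extend past $T_{\max}$.
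\end{proof}

\section{Cone angles larger than $\pi$ and proof of Theorem \ref{large}.}\label{seclarge}

\begin{proof}[Proof of Theorem \ref{large}]
Step 1: a classical flow with admissible exponent has bounded Ricci curvature for small $t>0$. By Theorem \ref{main} it is equivalent to the solution $(g,W)$ of Proposition \ref{exist}. The equivalence is the flow of $-W$, and it consists of isometries between metrics uniformly equivalent to $\bar g$. So $r$ changes by a bounded factor along every integral curve of $-W$.

Suppose that the coefficient $H$ of Proposition \ref{expansion} has a value $H_0\ne0$ at some $(y_0,t_0)$, on a component with $\beta>\frac12$. Consider an integral curve which passes through $y=y_0$, $r=\rho$ at time $t_0$, with $\rho$ small. For a time independent of $\rho$ it stays where $H$ is close to $H_0$. By item 4 of Proposition \ref{expansion}, during this time
\[
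\frac d{dt}\Re(H_0\z^b)\le-c\rho^{2b-2},\qquad\text{while}\qquad|\Re(H_0\z^b)|\le C\rho^b .
\]
This is impossible as $\rho\to0$, because $b<2$. Hence $H\equiv0$, and $\Ric$ is bounded on compact intervals of small positive times.

Step 2: blowing up at $t=0$. Suppose a metric flows classically and satisfies $|\Ric|\le Cr^{-\mu}$ near $\Sigma_0$, with $\mu<2$. By Step 1, Lemma \ref{max} applies to $|\Ric|$. It gives $|\Ric|\le C(r^2+t)^{-\mu/2}$ near $\Sigma_0$. In sector coordinates centered at $p\in\Sigma_0$ consider
\[
\lambda_j^\mu\Ric(\lambda_jx,\lambda_jy,\lambda_j^2t),\qquad\lambda_j\to0 .
\]
By (\ref{family}), the rescaled metrics converge smoothly on $\{r>0,\ t\ge0\}$ to a constant metric, which we make Euclidean by a linear change of coordinates. A subsequence of the rescaled tensors converges to a tensor $E$ on the flat cone with
\begin{equation}\label{limit}
\p_tE=\Delta E,\qquad\dv E=\tfrac12d\tr E,\qquad|E|\le C(r^2+t)^{-\mu/2}.
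\end{equation}
Its initial value, in the sense of distributions, is the weak limit $E_0$ of the initial values. The conditions (\ref{limit}) are linear in $E$. They imply that $E$ is bounded near $r=0$ when $t>0$.

Suppose $E$ satisfies (\ref{limit}), and $E_0$ is smooth on $\{r>0\}$ and independent of $y$. By Remark \ref{flatunique}, $E$ is independent of $y$. Put $e=\sum_aE_{aa}$. The $\z$-component of the second equation in (\ref{limit}) is $4\p_\zb E_{\z\z}=\p_\z e$. Therefore
\begin{equation}\label{obstruction}
\p_tE_{\z\z}=\p_\z^2e .
\end{equation}

Step 3: item 1. Write $r^b\tr K(\mathbf n)=\Re(k(y)\z^b)$, and choose $p$ with $k(p)\ne0$. The components of $r^bK(\mathbf n)$ are tangential and harmonic in $x$. Hence
\[
\Ric(g_0)=-\tfrac12\nabla_x^2\Re(k\z^b)+O(1).
\]
Apply Step 2 with $\mu=2-b$. Initially $e=0$, and $E_{\z\z}$ is a nonzero multiple of $\z^{b-2}$. By Remark \ref{flatunique}, $e\equiv0$. By (\ref{obstruction}), $E_{\z\z}$ does not depend on $t$. It is therefore unbounded for $t>0$, a contradiction.

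Step 4: item 2. Let $\psi=f(r)\cos\theta$, where $f\ge0$ is smooth, nonzero and supported in $(1,2)$. Let $\eta(y)$ be a cutoff equal to $1$ near $p$. With $\lambda_j=2^{-j^2}$ and $j_0$ large, put
\[
h=\eta(y)\sum_{j\ge j_0}\lambda_j^{2-\mu}\,\psi(x/\lambda_j)\,dy_1^2 .
\]
This tensor has the stated bounds, and $|\Ric(g_0+sh)|\le Cr^{-\mu}$ near $\Sigma_0$. Suppose that two values $s_1\ne s_2$ flow classically. Apply Step 2 to both along a common subsequence, subtract the limits and divide by $s_1-s_2$. We obtain a solution $E$ of (\ref{limit}) whose initial value is the linearized Ricci tensor of $\psi\,dy_1^2$. The linear change of coordinates only rescales $f$ and its argument, so we may assume that initially
\[
E_{\z\z}=-\tfrac12\p_\z^2\psi,\qquad e=-\tfrac12\Delta\psi .
\]
The bounded solution of the heat equation with initial value $\psi$ is
\[
\psi_t=\cos\theta\int_0^\infty\frac1{2t}e^{-\frac{r^2+r'^2}{4t}}I_b\Big(\frac{rr'}{2t}\Big)f(r')\,r'dr'=\Re(\z^b)\,F(r^2,t).
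\]
For $t>0$ the function $F$ is smooth and $F(0,t)>0$. Remark \ref{flatunique} gives $e=-\frac12\p_t\psi_t$. Integrating (\ref{obstruction}), we find
\[
E_{\z\z}=-\tfrac12\p_\z^2\psi_t=-\tfrac14b(b-1)F(0,t)\,\z^{b-2}+O(r^b).
\]
This is unbounded, which again contradicts (\ref{limit}).
\end{proof}

\section{Asymptotic behavior in positive curvature.}\label{secsphere}

We follow Hamilton's scheme \cite{Ha1,Ha2}. It is available because $\Rm$ and $\nabla R$ are bounded on compact subintervals of $(0,T_{\max})$, so that Lemma \ref{max} applies to every quantity below. We need two known results.

A \emph{pinching set} is a closed, convex, $O(n)$-invariant set of curvature tensors which is preserved by Hamilton's ODE and has the following property: for each $\vartheta<1$, its elements whose sectional curvatures are not $\vartheta$-pinched form a bounded set. Every compact subset of $\{\Ric>0\}$ for $n=3$, or of the open cone PIC1 for $n\ge4$, lies in a pinching set \cite{Ha1,Ha2,Br1}.

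For $t>0$, the metric is a smooth model metric up to $O(r^{\alpha'})$ in the coordinates of Section \ref{curv}. So it is an iterated edge metric in the sense of \cite{BKMR}. Such a metric, with curvature bounded below and angles at most $2\pi$, defines an Alexandrov space \cite[Corollary B]{BKMR}. In an Alexandrov space the tangent cones at interior points of a shortest path are all isometric \cite{Pe}. Hence shortest paths between points of $M^\circ$ avoid $\Sigma$, and the proof of Myers' theorem applies to them.

\begin{proof}[Proof of Theorem \ref{sphere}]
Let $F$ be closed, convex, $O(n)$-invariant and preserved by Hamilton's ODE. Then $u=\operatorname{dist}(\Rm,F)$ satisfies $(\p_t-\Delta)u\le C(1+|\Rm|)u$ in the viscosity sense. By Lemma \ref{max}, the condition $\Rm\in F$ is preserved. For $n=3$ we first apply this to $F=\{\Ric\ge c\}$. After moving the initial time, we may assume in both cases that $\Rm$ and $\nabla R$ are bounded initially, that $\Rm$ stays in a pinching set, and that $R\ge c>0$. In particular $|\Rm|\le CR$.

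Write $T=T_{\max}$, and let $R_-$ and $R_+$ be the infimum and supremum of $R$ at time $t$. From $(\p_t-\Delta)R=2|\Ric|^2$ and Theorem \ref{small} we get
\[
T<\infty,\qquad R_-\le\frac n{2(T-t)},\qquad R_+\ge\frac c{T-t}.
\]
Let $E$ be the trace-free Ricci tensor. The Bianchi identity gives $|\nabla\Ric|\le C|\nabla E|$. The usual evolution equations give $(\p_t-\Delta)(|\nabla R|^2/R)\le C|\nabla\Ric|^2$ and
\begin{equation}\label{E}
(\p_t-\Delta)|E|^2=-2|\nabla E|^2+4R_{ikjl}E^{ij}E^{kl}+\tfrac4nR|E|^2 .
\end{equation}
So for large $N$ the function $G=|\nabla R|^2/R+N|E|^2$ satisfies
\begin{equation}\label{G}
(\p_t-\Delta)G\le-2|\nabla R|^2+CR|E|^2 .
\end{equation}
By pinching, $|E|=o(R)$ as $R\to\infty$. Hence $(\p_t-\Delta)(G-\eta R^2)\le C_\eta$ for each $\eta\in(0,1)$, and $|\nabla R|^2\le\eta R^3+C_\eta R$.

Consider a ball of radius $LR_+^{-1/2}$ about a point where $R$ is almost maximal. On it $R=(1+o(1))R_+$ and $\Ric\ge R_+/2n$ as $t\to T$. For large $L$, Myers' argument shows that the ball contains $M^\circ$. Thus $R_-/R_+\to1$, the diameter is at most $C\sqrt{T-t}$, and $\Rm/R$ tends uniformly to a tensor of constant curvature. Comparison with the ODE for $R$ now gives $(T-t)R\to\frac n2$ uniformly.

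The zeroth order terms of (\ref{E}) are therefore $\big(\frac{2(n-2)}{n-1}+o(1)\big)|E|^2/(T-t)$. Hence $|E|\le C(T-t)^{\frac1n-1}$. By (\ref{G}), $|\nabla R|\le C(T-t)^{\frac1n-\frac32}$, and so $R_+-R_-\le C(T-t)^{\frac1n-1}$. We also have $(\p_t-\Delta)R\le\frac2n\big(1+C(T-t)^{2/n}\big)R^2$, which gives $R_+\ge\frac n{2(T-t)}-C(T-t)^{\frac2n-1}$. Together,
\[
\Big|\Ric-\frac g{2(T-t)}\Big|\le C(T-t)^{\frac1n-1}.
\]
In the time $s=-\log(T-t)$, the metrics $\hat g=g/(T-t)$ solve $\p_s\hat g=-2S$, with $S=\Ric-\frac12\hat g$ and $|S|_{\hat g}\le Ce^{-s/n}$. So they converge uniformly. Their curvature is bounded, and by Lemma \ref{uniform} they are $(\alpha',\beta)$ metrics with uniform constants. Hence the convergence is locally smooth, and the limit is an $(\alpha',\beta)$ metric of constant curvature $\frac1{2(n-1)}$.
\end{proof}

\section{Appendix: a maximum principle.}

Here $\alpha\in(0,1)$ is arbitrary, and $\mu$ may depend on the component of $\Sigma$.

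\begin{lem}\label{max}
Let $(g,W)$ be an $(\alpha,\beta)$ Ricci flow on $[0,T]$, and let
\[
P=\p_t-\Delta_g-W\cdot\nabla-\Lambda r^{\alpha-2},
\]
where $\Lambda$ is a constant. Let $u\ge0$ be continuous on $M^\circ\times[0,T]$, with $Pu\le0$ in the viscosity sense. Suppose that $u=O(r^{\alpha-2})$, and that $u$ is bounded on $M^\circ\times[\tau,T]$ for every $\tau>0$. If $u(\cdot,0)\le Nr^{-\mu}$ with $\mu<2$, then
\[
u\le CN(r^2+t)^{-\mu/2}.
\]
In particular $u\equiv0$ if $u(\cdot,0)=0$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{max}]
Near $\Sigma$ put $\varrho=|r\p_r|_{g(t)}\asymp r$. For a constant metric invariant under the holonomy, $|\nabla\varrho|=1$ and $\log\varrho$ is harmonic. So by (\ref{family}), for a function $F(\varrho,t)$,
\begin{equation}\label{radial}
PF=\Box F+O(r^{\alpha-2})\big(|F|+\varrho|F'|+\varrho^2|F''|\big),\qquad\Box=\p_t-\p_\varrho^2-\varrho^{-1}\p_\varrho .
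\end{equation}
In particular $\Psi_\infty=|\log\varrho|^{1/2}$ is a strict supersolution near $\Sigma$.

Put $D=\varrho^2+t$. For $p<1$, let $H_p$ be the solution of the heat equation on $\mathbb R^2$ with initial value $\varrho^{-2p}$. By scaling, $H_p\asymp D^{-p}$ and $\varrho|H_p'|+\varrho^2|H_p''|\le CD^{-p}$. Take $p=\mu/2$ and $p<p'<\min\{1,p+1\}$, and set
\[
\Psi_\mu=H_p+t^{p'-p}H_{p'}-\epsilon_1\varrho^\alpha D^{-p-\frac\alpha2}.
\]
The second term contributes at least $cD^{-p-1}$ to $\Box\Psi_\mu$. The third contributes $\epsilon_1\alpha^2\varrho^{\alpha-2}D^{-p-\frac\alpha2}+O(\epsilon_1D^{-p-1})$. For small $\epsilon_1>0$ we thus have
\[
\Psi_\mu\asymp D^{-p},\qquad\Box\Psi_\mu\ge cr^{\alpha-2}D^{-p-\frac\alpha2}.
\]
By (\ref{radial}), $P\Psi_\mu>0$ when $D$ is small. Now replace each barrier $\Psi$ by $e^{Kt}(\eta\Psi+1-\eta)$, where $\eta(r)$ is a cutoff near $\Sigma$ and $K$ is large. This gives strict supersolutions on all of $M^\circ$ for a fixed time $t_1>0$. The construction can be started at any time $\tau$.

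Fix $\mu'\in(2-\alpha,2)$ and $\epsilon>0$. For all small $\tau>0$ we have $u(\cdot,\tau)\le Nr^{-\mu}+\epsilon r^{-\mu'}$. This holds near $\Sigma$ because $u=O(r^{\alpha-2})$, and elsewhere by continuity. On $[\tau,t_1]$ the function $u$ is bounded, while $\Psi_\infty\to\infty$ at $\Sigma$. With the barriers started at time $\tau$, the classical maximum principle gives
\[
u\le CN\Psi_\mu+C\epsilon\Psi_{\mu'}+\epsilon\Psi_\infty .
\]
Let $\tau\to0$ and then $\epsilon\to0$. Later times are reached by repeating the argument with $\mu=0$.
\end{proof}

\begin{rmk}\label{flatunique}
On the flat cone the same proof applies, with the additional barrier $e^{Kt}(1+r^2+|y|^2)^l$ for large $l$. It shows that a solution $v$ of the heat equation, of any weight, vanishes if it has zero initial value and $|v|\le C+C(r^2+t)^{-\mu/2}$ for some $\mu<2$.
\end{rmk}

\end{document}
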